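# Double-exponential growth for the 2D Euler equation without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional ideal flow past an obstacle. For every smooth obstacle, we construct arbitrarily small smooth perturbations of the potential flow, with compactly supported vorticity, whose vorticity gradient grows double exponentially for all time. For a large class of obstacles, we prove that such growth occurs on an open set of data, at a rate arbitrarily close to $\frac2\pi\|\omega\|_{L^\infty}$. No symmetry of the domain or the data is assumed.

## 1. Introduction

The vorticity gradient of a smooth 2D Euler flow grows at most double exponentially. Kiselev and Šverák [KS] showed that this bound is attained in the disc. They asked whether such examples exist in an arbitrary smooth domain, and suggested that the growth should be fairly common in domains with boundary.

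The best results known to us are the following.

* Double-exponential growth was extended to bounded domains with a symmetry axis by Xu [X]. Zlatoš [Z] obtained it on the half-plane and other symmetric domains, and identified the maximal rate $\frac2\pi\|\omega\|_{L^\infty}$. These constructions, like the one on the hemisphere [CFQ], require odd vorticity.
* Chen and Zhang [CZ] obtained double-exponential growth on $\mathbb R^2$ for a solution assembled from infinitely many components. Its vorticity is not integrable and its velocity is unbounded.
* For open sets of data, linear growth is known [N, DEJ]. The fastest known rate is $\limsup\|\nabla\omega\|_{L^\infty}/(t\ln t)=\infty$, due to Jeong, Yao and Zhou [JYZ]. Alazard and Said [AS] proved generic unboundedness, without a rate.

Two questions therefore remain. Does double-exponential growth occur in smooth domains with no symmetry? Can it occur on an open set of data? We answer both affirmatively.

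### Setting and results

Let $D$ be the exterior of a $C^\infty$ Jordan curve, called the *wall*. We consider
$$\omega_t+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \Delta\psi=\omega,\qquad \psi|_{\partial D}=0,\qquad \nabla^\perp=(\partial_2,-\partial_1).$$
Let $\Phi$ map $D$ conformally onto the exterior of the unit disc, fixing $\infty$. Write $\Phi=e^{y-is}$, with $s\in\mathbb R/2\pi\mathbb Z$ and $y>0$. We take
$$\psi=\psi_0+\tilde\psi,\qquad \psi_0=\sinh y\,\sin s+\Gamma y,\qquad |\Gamma|<1,$$
where $\nabla^\perp\tilde\psi$ vanishes at infinity and has no circulation around the wall. For data in $C_c^\infty(\overline D)$ there is a unique global smooth solution; see [K].

The flow $\psi_0$ is the potential flow past the obstacle. It has a front stagnation point $P$ and a rear one $Q$, on the wall at $s_P=-\arcsin\Gamma$ and $s_Q=\pi-s_P$. By rotating $\Phi$ and rescaling time, we cover every nonzero velocity at infinity and every circulation that gives two such points. With $m=|\Phi'/\Phi|^2$, the strain rates at these points are
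$$\lambda_P=m(P)\sqrt{1-\Gamma^2},\qquad \lambda_Q=m(Q)\sqrt{1-\Gamma^2}.$$
Put $\nu=\lambda_P/\lambda_Q$.

**Theorem 1 (every obstacle).** There is an absolute constant $c_0>0$ with the following property. For every $D$, $\Phi$ and $|\Gamma|<1$ there are $w\in C_c^\infty(\overline D)$ with $\|w\|_{L^\infty}\le2$ and $c_1,\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$, the solution with datum $\varepsilon w$ satisfies
$$\|\nabla\omega(t)\|_{L^\infty}\ge c_1\varepsilon\exp\big(e^{c_0\varepsilon t}\big)\qquad\text{for all }t\ge0 .$$

**Theorem 2 (an open set of data).** For every $\kappa>0$ there is $\delta>0$ with the following property. If $\nu\le\delta$, there is $w\in C_c^\infty(\overline D)$ such that, for each compact $S\supset\operatorname{supp}w$, there are $\eta,\varepsilon_0>0$ for which every smooth $\omega_0$ with
$$\operatorname{supp}\omega_0\subset S,\qquad \|\omega_0-\varepsilon w\|_{C^1}<\eta\varepsilon,\qquad 0<\varepsilon<\varepsilon_0,$$
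generates a solution satisfying
$$\liminf_{t\to\infty}\frac{\ln\ln\|\nabla\omega(t)\|_{L^\infty}}{t}\ge(1-\kappa)\,\frac2\pi\,\|\omega_0\|_{L^\infty}.$$

Any two distinct wall points can serve as $P$ and $Q$, for a suitable stream direction and circulation. So Theorem 2 applies to any obstacle for which $\max_{\partial D}|\Phi'|/\min_{\partial D}|\Phi'|\ge\delta^{-1/2}$. For an ellipse this ratio is the aspect ratio.

The condition also holds for every smooth curve that is uniformly close enough to a given polygon. Otherwise the maximum principle and Carathéodory's convergence theorem would bound $|\Phi'|$ above and below for the polygon, which is false at a corner. Thus Theorem 2 covers a set of smooth obstacles that is open and dense in the uniform topology.

Both proofs use the stream to carry ejected vorticity away. Theorem 1 answers the question of [KS] for flow past an arbitrary obstacle. We do not settle it for bounded domains.

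### Method

The growth mechanism is that of Zlatoš [Z], which builds on [KS]. One lets an inner and an outer scale both shrink with the flow. All vorticity beyond the outer scale then cancels from the equation for their ratio, and the vorticity between them drives double-exponential growth.

Symmetry is normally what keeps vorticity of the wrong sign away from the collapsing point. We replace it in two ways.

* For Theorem 1, a thin vortical layer along the wall produces a shear. The shear makes the normal line through a wall particle a one-way barrier.
* For Theorem 2, we propagate a vorticity profile that varies slowly in the logarithm of the distance to that particle.

Both arguments require control, for all time, of the layer that the flow drags from $P$ to $Q$. This occupies Sections 4 and 5.

## 2. Preliminaries

We work in the coordinates $(s,y)$. Particles move with velocity $u=m(\psi_y,-\psi_s)$, where $\Delta_{s,y}\psi=\omega/m$, and the flow preserves $m^{-1}ds\,dy$. The steady velocity is
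$$U=m\,(\cosh y\sin s+\Gamma,\ -\sinh y\cos s).$$
The kernel giving $\nabla_x\tilde\psi$ is bounded by a multiple of $|x-x'|^{-1}$, by the method of images. Hence (cf. [ILN])
$$\|\nabla_x\tilde\psi\|_{L^\infty}\le C_D\|\omega\|_{L^1}^{1/2}\|\omega\|_{L^\infty}^{1/2}.\tag{2.1}$$
The right side is conserved and will be $O(\varepsilon)$. By elliptic regularity, $\nabla\tilde\psi$ is also log-Lipschitz near the wall with constant $O(\varepsilon)$.

**Constants.** Parameters are chosen in the following order.

1. A number $M\ge10$ and, for Theorem 2, constants $C_1,K_0,K_1,\delta$. These do not depend on the obstacle.
2. The obstacle and its potential flow and, for Theorem 2, $w$ and $S$.
3. A small $a>0$. We put $b=Ma$ and $\ell_a=\ln(1/a)$.
4. A small $y_0>0$, and then the remaining parameters of the data.
5. Large bootstrap constants, denoted $K$, and finally $\varepsilon$.

The letter $C$ denotes absolute constants. Constants $C_M$ depend only on $M$, constants $C_D$ also on the obstacle and $\psi_0$, and constants $C_a$ also on $a$. The notation $\lesssim$ and $O(\cdot)$ allows dependence on everything except $t$, $\varepsilon$ and the current $K$.

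A quantity is *small* if it can be made as small as needed by decreasing $a$ and then $\varepsilon$. A function $e(t)\ge0$ along a trajectory is *negligible* if its time integral is small.

**Geometry.** Up to a time change, $U$ is the classical flow past a cylinder. The set $\{\psi_0=0\}$ consists of the wall, a streamline from infinity to $P$, and a streamline from $Q$ to infinity. All other orbits escape downstream. For small $a$ and $\varepsilon$, the flow of $u$ has two properties.

* **(G1)** If $a/4\le|s-s_Q|\le3a$ and $y\le b$, then $u_1$ points towards $Q$ and $|u_1|\gtrsim1$.
* **(G2)** A particle with $|s-s_Q|\le3a$ and $b\le y\le2b$ has $y>b$ at all later times.

Property (G1) follows from $b^2\ll a$. For (G2), note that $\psi_0/y$ is small at the starting point. Along the $U$-orbit, $|\sin s|=|\psi_0-\Gamma y|/\sinh y$ therefore stays away from $1$, and $y$ increases. The orbit reaches a far downstream half-plane in bounded time. By (2.1) the true trajectory follows it there, and that half-plane is forward invariant.

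Let $W=\{|s-s_Q|>a/2,\ 0\le y<b\}$. We call a solution *prepared* if the following hold at time $0$.

* $\|\omega\|_{L^\infty}\le2\varepsilon$ and $\|\omega\|_{L^1}+\|\nabla\omega\|_{L^\infty(W)}\lesssim\varepsilon$.
* Each point of $\operatorname{supp}\omega$ either lies in $\{y<y_0\}\cup\{|s-s_Q|<a/4,\ y\le b\}$, or has its whole forward trajectory in $\{y>b\}$.

Solutions in Sections 4 and 5 are prepared. A particle is *vortical* if it lies in $\operatorname{supp}\omega$.

## 3. Two half-plane estimates

Write $z=(\xi,y)$, and let $B_r$ be the upper half-disc of radius $r$ about the origin. Let $\varpi$ be bounded with compact support in $\{y\ge0\}$. Let $v$ be its half-plane velocity $\nabla^\perp\Delta^{-1}\varpi$, minus the value of that velocity at the origin.

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Throughout the paper, $\rho=e^{-\ell}$. Define
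$$I(\ell)=\frac2\pi\int\frac{\xi y}{|z|^4}\,\chi\Big(\frac{|z|}\rho\Big)\varpi\,dz,\qquad [F]_\rho=\sup_{r\ge\rho}\Big(\frac\rho r\Big)^{1/2}\Big(\frac1{r^2}\int_{B_r}|F|^3\Big)^{1/3}.$$
The first lemma is a version of the key lemma of [KS, Z] that needs no symmetry.

**Lemma 1.** For every constant $\bar c$ and all $|z|\le4M\rho$,
$$|v(z)-I(\ell)(-\xi,y)-(\bar cy,0)|\le C_M\,\rho\,[\varpi-\bar c]_\rho .$$

*Proof.* Extend $\varpi$ oddly in $y$ and use complex notation. Then
$$v_1-iv_2+I z=\frac i{2\pi}\int_{\mathbb C}\Big(\frac{z}{z'(z-z')}+\chi\Big(\frac{|z'|}{\rho}\Big)\frac z{z'^2}\Big)\varpi(z')\,dz'.$$
The kernel is at most $C_M(|z-z'|^{-1}+|z'|^{-1})$ for $|z'|\le8M\rho$, and at most $C_M\rho^2|z'|^{-3}$ elsewhere. Hölder's inequality on dyadic annuli bounds the contribution of $\varpi-\bar c$.

To compute the contribution of the constant, take $\varpi=\bar c\,1_{B_r}$. Then $I=0$ by symmetry, and $v=(\bar cy,0)+O(|\bar c||z|^2/r)$ by scaling and reflection. Let $r\to\infty$. ∎

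**Lemma 2.** Let $|\xi|=\rho$ and $0<\tau\le\rho$, and let $B$ be the half-disc of radius $\rho/2$ about $(\xi,0)$. Suppose that, for some function $\varpi_0$,
$$|\varpi(\xi',y')-\varpi_0(y')|\le\beta\,(1+|\xi'-\xi|/\tau)\,1_{\{y'\le\tau\}}\quad\text{on }B.$$
Then for $0<y\le M\rho$ and every constant $\bar c$,
$$|v_2(\xi,y)/y-I(\ell)|\le C_M[\varpi-\bar c]_\rho+C\beta\,(1+\ln^+(\tau/y)).$$

*Proof.* For $y\ge\rho/4$, use Lemma 1. For smaller $y$, let $G$ be the Green function of the half-plane. It satisfies
$$\int_{\mathbb R}|\partial_\xi G|\,d\xi'=\frac1\pi\ln\frac{y+y'}{|y-y'|},\qquad\int_{\mathbb R}|\xi-\xi'||\partial_\xi G|\,d\xi'=\min(y,y').$$
Hence $q=-\partial_\xi\Delta^{-1}[1_B(\varpi-\varpi_0)]$ obeys $|q|\le C\beta\rho$ on $B$, and $|q(\xi,y)|\le C\beta y(1+\ln^+(\tau/y))$.

The function $v_2-Iy-q$ is harmonic in $B$ and vanishes on the wall. By Lemma 1 it is bounded by $\rho\,(C_M[\varpi-\bar c]_\rho+C\beta)$. The gradient estimate for harmonic functions finishes the proof. ∎

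## 4. The layer created at the front

By connectedness, some wall trajectory $p(t)$ never leaves $W$. Necessarily $p=s_P+O(\varepsilon)$. Put
$$c=\omega(t,p(t),0),\qquad \theta(t)=\exp\Big(-\int_0^t\partial_su_1(t',p(t'),0)\,dt'\Big).$$
Let $Y$ be the smooth linearizing coordinate on the wall minus $Q$, defined by $U_1Y'=\lambda_PY$ and $Y'(s_P)=1$.

**Lemma 3.** We have $\dot\theta/\theta=-\lambda_P+O(\varepsilon)$. Along vortical trajectories in $W$, the ratio $y/\theta$ changes by at most a factor $A_0=C_a$. In particular $y\le A_0y_0\theta$ on $W\cap\operatorname{supp}\omega$. Moreover,
$$|\omega_s|+\theta|\omega_y|\lesssim\varepsilon\quad\text{in }W\cap\{|s-s_Q|\ge2a/3\}.\tag{4.1}$$
While a wall trajectory $s(t)$ lies in this last set,
$$Y(s(t))-Y(p(t))=(1+O(\varepsilon))\,\theta(t)^{-1}\big(Y(s(0))-Y(p(0))\big).\tag{4.2}$$

*Proof.* Let $d=\min(b,|s-s_Q|-a/2)$. We bootstrap the following bounds in $W$:
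$$\dot\theta/\theta\le-\lambda_P/2,\qquad y\le2A_0y_0\theta\ \text{ on }\operatorname{supp}\omega,\qquad Z:=\theta|\omega_y|+y_0^{-1/2}d^{1/2}|\omega_s|\le K\varepsilon .$$
Under these bounds, (G1) and (G2) show that a vortical particle in $W$ has always been in $W$ and started in $\{y<y_0\}$.

*Elliptic estimates.* Let $q=\tilde\psi_s$, so that $\Delta q=\partial_s(\omega/m)$ and $q=0$ on the wall. At points of $W$ with $y\le2A_0y_0\theta$, we claim that
$$|\nabla^2\tilde\psi|\lesssim K\varepsilon d^{-1/4},\qquad |q_s|\lesssim K\varepsilon\theta d^{-5/4}.\tag{4.3}$$

Suppose first that $y\le d/8$. On the half-disc of radius $d/2$ about $(s,0)$, write $q=q_1+q_2$, where $q_1$ is the half-plane Green potential of the source restricted to that half-disc. The source is $O(K\varepsilon d^{-1/2})$ and lies in a strip of thickness $O(\theta)$. Since $|\nabla G|=y'/(\pi|z-z'||z-\bar z'|)$, we get
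$$|\nabla q_1|\lesssim K\varepsilon d^{-1/2}\min(\theta,d).$$
The function $q_2$ is harmonic and vanishes on the wall. By the log-Lipschitz bound it is $O(K\varepsilon d^{3/4})$. On the half-disc of half the radius, it follows that $|\nabla q_2|\lesssim K\varepsilon d^{-1/4}$ and $|\nabla^2q_2|\lesssim K\varepsilon d^{-5/4}$. Together with $\tilde\psi_{yy}=\omega/m-q_s$, this gives (4.3).

If $y>d/8$, the interior gradient estimate on a disc of radius $d/8$ gives the first bound in (4.3). The second follows because $\theta\gtrsim d$ in this case.

For $|s-s_P|\le a$, the same decomposition gives
$$|\nabla q(s,y)-\nabla q(p,0)|\lesssim K\varepsilon(|s-p|+\theta).\tag{4.4}$$
Also, (4.3) gives $\dot\theta/\theta=-\lambda_P+O(K\varepsilon)$.

*Trajectories.* While $|s-s_P|\le a$, we have $\frac d{dt}|s-p|\ge\frac12\lambda_P|s-p|-C_a\theta$. Hence $\int|s-p|\,dt\le C_a$. By (4.4), both $u_2/y$ and $\partial_yu_2$ differ by at most $C_a(|s-p|+\theta)$ from
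$$\partial_yu_2(p,0)=\tfrac d{dt}\ln\big(\theta\,m(p,0)\big).$$
After leaving $\{|s-s_P|\le a\}$, the particle moves with speed at least $1/C_a$ until it exits $W$. Thus $d^{-3/4}$ is integrable over this part of the trajectory.

It follows that $y/\theta$ and $\theta^{-1}\exp\int\partial_yu_2$ change by at most a factor $C_a$. This defines $A_0$ and improves the support bound. Similarly, $\exp(-\int_{t'}^t\partial_su_1)\le C_ae^{-\lambda_P(t-t')/2}$.

*Gradients.* Along trajectories,
$$\tfrac d{dt}\omega_s=-\partial_su_1\,\omega_s-\partial_su_2\,\omega_y,\qquad \tfrac d{dt}\omega_y=-\partial_yu_1\,\omega_s-\partial_yu_2\,\omega_y .$$
By (4.3), $|\partial_yu_1|\le C_ad^{-1/4}$ and $|\partial_su_2|\le C_ay_0\theta+O(K\varepsilon\theta d^{-5/4})$. Duhamel's formula gives
$$\theta|\omega_y|\le O(\varepsilon)+C_ay_0^{1/2}K\varepsilon,\qquad|\omega_s|\le O(\varepsilon)+C_ay_0K\varepsilon+O(K^2\varepsilon^2d^{-1/4}).$$
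So $Z\le K\varepsilon/2$ if we take $y_0$ small, then $K$ large, then $\varepsilon$ small. This closes the bootstrap.

*Proof of (4.2).* Put $F=Y'(u_1-U_1)$ on the wall. By (4.3) and (4.4),
$$\tfrac d{dt}\ln|Y(s)-Y(p)|=\lambda_P+F_s(t,p)+O\big(\varepsilon(|s-p|+\theta)\big).$$
The error has integral $O(\varepsilon)$. The main term equals $\frac d{dt}\ln(Y'(p)/\theta)$. ∎

## 5. The flow near the rear stagnation point

### 5.1. Expansion of the velocity

Let $X(t)$ be the wall trajectory with $X(0)=s_Q$. Since $Q$ attracts along the wall,
$$|X-s_Q|+|\dot X|\le C_D\sup_t\|\nabla_x\tilde\psi\|_{L^\infty}\lesssim\varepsilon.\tag{5.1}$$
Put $\xi=s-X(t)$, $z=(\xi,y)$ and $m_X=m(X,0)$. Particles enter the box $\mathcal B=\{|\xi|\le a,\ y\le b\}$ only through its sides. They leave only through its top, and never return.

Let $\varpi=(m_X/m)\,\omega$ on $\{|\xi|\le2a,\ y\le b\}$ and $\varpi=0$ elsewhere. Define $v$ and $I$ as in Section 3. Then
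$$\dot z=\bar u+\frac m{m_X}v,\qquad \bar u=m\nabla^\perp\bar\psi-(\dot X,0),\qquad \bar u(0)=0.$$
Here $\bar\psi$ is harmonic in $\{|\xi|<2a,\ y<b\}$ and vanishes on the wall. It is $O(\varepsilon)$-close to $\psi_0$ in $C^1(\mathcal B)$ and in $C^4(\mathcal B\cap\{y\le b/2\})$. Set
$$\lambda(t)=-\partial_\xi\bar u_1(0)=\lambda_Q+O(\varepsilon),\qquad \Omega(t,\ell)=\lambda(t)+I(t,\ell).$$
The function $\Omega$ is the strain at scale $\rho$, and $|\partial_\ell\Omega|\le C\varepsilon$.

On the wall $\bar\psi_{yy}=-\bar\psi_{ss}=0$. Taylor expansion therefore gives
$$\partial_y\bar u_1(0)=\frac{m_y}{m}\dot X,\qquad\Big|\frac{\bar u_2}y-\lambda-\frac d{dt}\ln m_X\Big|\le C_D|z|,\tag{5.2}$$
and $|\bar u_1+\lambda\xi|\le C_D(\xi^2+by)$. Combine these with Lemma 1. For $z\in\mathcal B$ with $|z|\le4M\rho$ and $\rho\le a$, we obtain
$$|\dot z-\lambda(-\xi,y)-v|\le\rho^{5/4}+b^{1/2}y,\qquad|v-I(\ell)(-\xi,y)|\le C_2\varepsilon\rho,\tag{5.3}$$
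where $C_2=C_M$.

### 5.2. An invariant funnel

Given $L(0)\ge\ell_a+5$, define
$$\dot L=\Omega(t,L)-3C_2\varepsilon-4e^{-L/4},\qquad\mathcal F(t)=\{z\in\mathcal B:|\xi|\le e^{-L}+y/M\}.\tag{5.4}$$
We divide the particles in $\mathcal B$ into three classes, and assign a scale $\rho=e^{-\ell}$ to the first two.

* *Incoming* particles lie outside $\mathcal F$. For them $\rho=|\xi|$.
* *Outgoing* particles lie in $\mathcal F$ and have $y\ge Me^{-L}$. For them $\rho=y/M$.
* The rest of $\mathcal F$ is the *core*.

For the rest of Section 5 we work on a time interval $[0,T]$ on which
$$\Omega(t,\ell)\ge\lambda_Q-\sqrt\varepsilon\qquad\text{for all }\ell\le L(t).\tag{$\star$}$$
We allow $L\equiv\infty$. Then $\mathcal F$ is a cone and there is no core.

**Lemma 4.** Particles leave $\mathcal F$ only through the top of $\mathcal B$. For incoming particles, $\dot\ell-\Omega(t,\ell)$ is small. For outgoing particles, $\dot\ell+\Omega(t,\ell)$ is small, so they rise and remain outgoing.

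*Proof.* The statements about $\dot\ell$ follow from (5.3). On the side of $\mathcal F$, take $\rho=|\xi|=e^{-L}+y/M$. Then (5.3) gives
$$\tfrac d{dt}(|\xi|-y/M)\le-\Omega(t,\ell)(e^{-L}+2y/M)+2(C_2\varepsilon\rho+\rho^{5/4}+b^{1/2}y).$$
We have $|\Omega(t,L)-\Omega(t,\ell)|\le C\varepsilon e^Ly/M$ and $\rho^{5/4}\le2e^{-5L/4}+2a^{1/4}y/M$. By $(\star)$, the term $-2\Omega y/M$ absorbs all errors proportional to $y$. What remains is strictly less than $-\dot Le^{-L}$. ∎

### 5.3. The layer near $Q$

Let $\Lambda(t)=\exp\int_0^t\lambda$. For $a/\Lambda(t)\le\rho\le a$, define $t_1\in[0,t]$ and $\tau$ by
$$\rho\Lambda(t)=a\Lambda(t_1),\qquad \tau(t,\rho)=a^2\theta(t_1)/\rho .$$
In the linear flow, a particle now at $|\xi|=\rho$ entered $\mathcal B$ at time $t_1$. If it entered at height $a\theta(t_1)$, its present height is $\tau$.

We have $\partial\ln\tau/\partial\ln\rho=-1-\nu+O(\varepsilon)$. Hence there is a unique $R(t)$ with $\tau(t,R)=R$. It satisfies $R(0)=a$, $\theta(t)\lesssim R^2$, and
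$$\frac{\dot R}R=-\frac{\nu}{2+\nu}\lambda_Q+O(\varepsilon),\qquad \tau\le\frac{R^2}\rho\Big(\frac R\rho\Big)^{\nu/2}\quad\text{for }\rho\ge R.\tag{5.5}$$
Put
$$E=\min(\rho/R,\ R/\rho)^{1/6}.$$
By $(\star)$ and (5.5), the ratio $R/\rho$ increases at least at a fixed exponential rate along incoming trajectories. The same holds along solutions of $\dot\ell=\Omega$ with $\ell\le L$. On all these curves $\int E\,dt\lesssim1$, and $K\varepsilon E$ and $K\varepsilon R$ are negligible. On incoming trajectories $\rho^{1/4}$ is also negligible. Similarly, $e^{-L}\le R/100$.

To each incoming particle we attach a number $h$. If it entered $\mathcal B$ at time $t_0$ and height $y_{\rm in}$, put
$$h=\min\big(1,\ y_{\rm in}/(a\theta(t_0))\big).$$
For particles initially in $\mathcal B$ we take $t_0=0$.

**Proposition 5.**

(i) For $r\ge R$, we have $|B_r\cap\operatorname{supp}\varpi|\lesssim r^2(R/r)^{1/2}$. For $\rho\ge R$ and $|z|\le4M\rho$,
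$$|I|+|\partial_\ell I|+|v(z)|/\rho\lesssim\varepsilon E.$$

(ii) Along an incoming trajectory with $\rho\ge R$, the quantity $1+\ln^+(\tau/y)$ stays within a factor $2$ of $1+\ln(1/h)$.

*Proof.* For $R\le|\xi|=\rho\le a$ and $y\le M\rho$, we bootstrap
$$|v|\le K\varepsilon E\rho,\qquad |v_2|\le K\varepsilon E\,y\,(1+N^+),\qquad\text{where }N=\ln(\tau/y).\tag{5.6}$$
At $t=0$ only $\rho=a$ occurs, and (5.6) follows from Lemmas 1 and 2.

*Heights.* Let $\mu=y/\rho\le M$. By (5.3) and (5.6), $\dot\mu\ge\lambda_Q\mu-K\varepsilon E-\rho^{1/4}$. So $\int\mu\,dt\le C_D$, and $b^{1/2}\mu$ is negligible. By (5.2), (5.3) and (5.6), there is a negligible $e$ with
$$\Big|\frac d{dt}\ln(\rho\Lambda)\Big|\le e,\qquad\Big|\frac d{dt}\ln\frac y{\Lambda m_X}\Big|\le e\,(1+N^+).$$
The definition of $\tau$ then gives $|\frac d{dt}(N+\ln m_X)|\le C_D\,e\,(1+N^+)$. Since $\ln m_X$ oscillates by $O(\varepsilon)$, Gronwall's inequality proves (ii).

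Vortical particles enter with $h\le A_0y_0/a$. By taking $y_0$ small, we make $N$ as large as we wish for these particles while $\rho\ge R$.

*Areas.* By (5.5), $\int_R^a\tau\,d\rho\lesssim R^2$. Together with Lemma 3, this shows that at each time $t'$ the vortical fluid in $\{y\le b\}$ that is not outgoing has area $O(R(t')^2)$.

It suffices to treat $R\le r\le3b$. Define $t_*$ by $e^{\lambda_Qt_*}=(r/R)^{1/2}$. If $t_*>t$, then $R\ge ae^{-\lambda_Qt}$ forces $r\lesssim R$, and there is nothing to prove. Otherwise, trace the particles of $B_r\cap\operatorname{supp}\varpi$ back to time $t-t_*$.

* Those that were then outgoing lay within $O(re^{-\lambda_Qt_*/2})$ of the origin.
* The others have total area $O(R(t-t_*)^2)=O(rR)$.

This proves the area bound. The rest of (i) follows by dyadic summation and Lemma 1 with $\bar c=0$. It improves the first bound in (5.6).

*Flatness.* It remains to improve the second bound in (5.6). If $\rho\le2R$, apply Lemma 2 with $\rho$ in place of $\tau$, $\varpi_0=0$ and $\beta=C\varepsilon$.

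Now let $\rho>2R$. In the half-disc $B$ of Lemma 2, the vorticity is supported in $\{y\le\tau(t,\rho)\}$. We claim that in $B$
$$|\omega(\xi',y)-\omega(\xi,y)|\lesssim\varepsilon\Theta,\qquad\text{where }\Theta=|\xi'-\xi|/\rho+E.\tag{5.7}$$
We may assume that $\Theta$ is below any fixed threshold and that one of the two points is vortical. If $|\xi'|\ge a$, the claim follows from (4.1).

Otherwise, follow both particles backward to the time $t_0$ at which the first of them reaches the side of $\mathcal B$. By (ii), both stay in $\{y\le\tau\}$, and all values of $1+N$ on the two trajectories are comparable. Using (5.6), $K\varepsilon\le1$ and $\tau/\rho\le E$, each trajectory satisfies
$$\dot\ell=F_1(t,\ell)+O(E),\qquad\tfrac d{dt}\ln y=F_2(t,\ell)+O(E(1+N)).$$
Here $F_1=-\bar u_1(\xi,0)/\xi$ and $F_2=\partial_y\bar u_2(\xi,0)$, so $|\partial_\ell F_j|\lesssim\rho$.

Along each trajectory $\int\rho\,dt'\lesssim1$ and $\int_{t_0}^tE\,dt'\lesssim E(t)$. Gronwall's inequality gives $|\ell-\ell'|\lesssim\Theta$ throughout, and then $|\ln(y/y')|\lesssim\Theta(1+N)$. At time $t_0$, with $N$ evaluated at the higher particle,
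$$|y-y'|/\theta(t_0)\lesssim e^{-N}(1+N)\,\Theta\lesssim\Theta .$$
Now (4.1) gives (5.7).

Since $\tau/\rho\le E$, Lemma 2 applies with $\varpi_0=\varpi(\xi,\cdot)$, $\bar c=0$ and $\beta=O(\varepsilon E)$. The resulting constant does not depend on $K$, so the bootstrap closes. ∎

The next lemma continues the height bound to scales below $R$.

**Lemma 6.** Suppose that along an incoming trajectory, whenever $\rho\le R$,
$$v_2/y\ge I(t,\ell)-(\beta+K\varepsilon E)(1+\ln^+(\rho/y)),$$
where $\beta$ is a constant with $\beta(1+\ln(1/h))\lesssim\varepsilon$. Then $y\ge e^{-2}h^3R$ whenever $\rho\le R$.

*Proof.* Now put $N=\ln(R/y)$. At the first time with $\rho\le R$, we have $1+N^+\le2(1+\ln(1/h))$, by Proposition 5(ii) or by the definition of $h$.

As long as $1+N^+\le3(1+\ln(1/h))$, (5.2) and $(\star)$ give
$$\dot N\le-\tfrac12\lambda_Q+2(\beta+K\varepsilon E)(1+N^+)\le2K\varepsilon E\,(1+N^+).$$
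Since $K\varepsilon E$ is negligible, the bound with factor $3$ is never reached. ∎

## 6. Proof of Theorem 1

Take $M=10$ and
$$w=\chi_0(y/y_0)+\gamma\varphi .$$
Here $\gamma>0$ is a small absolute constant. The cutoff $\chi_0$ is smooth, takes values in $[0,1]$, equals $1$ on $[0,\frac12]$, and is supported in $[0,1)$. The function $\varphi$ is smooth, takes values in $[0,1]$, and is supported in $\{\xi>0,\ |z|<y_0/2\}$. We specify it in Step 3.

The solution is prepared, with constants independent of $\varphi$. Write $\omega=\omega^0+\omega^1$, where the two terms are transported from $\varepsilon\chi_0(y/y_0)$ and $\varepsilon\gamma\varphi$.

Assume that $(\star)$ holds for all $\ell$ on $[0,T]$, and use Section 5 with $L\equiv\infty$. At $t=0$ it holds strictly, since $I=O(\varepsilon)$.

**Step 1: $\omega^0=\varepsilon$ on $B_{c_2R}$, for some $c_2>0$ independent of $t,\varepsilon,\varphi$.**

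An incoming particle with $\omega^0\ne\varepsilon$ has $h\gtrsim1$. This is clear if it starts in $\mathcal B$. If it enters later and is vortical, it follows from the bound on $y/\theta$ in Lemma 3. If it is not vortical, it follows from (4.1), because $\omega=\varepsilon$ on the wall in $W$.

By Lemma 2 with $\tau=\rho$, the hypothesis of Lemma 6 holds with $\beta=C\varepsilon$. So such a particle has $|z|\gtrsim R$ while it is incoming. Afterwards it rises, while $R$ decreases. The same applies to particles that start in the cone with $y\ge y_0/2$.

**Step 2: a one-way barrier.**

Let $\xi=0$ and $0<y\le\varepsilon^2R$. By Step 1, $[\varpi-\varepsilon]_y\le C\gamma\varepsilon+O(\varepsilon^2)$. Lemma 1 gives
$$v_1\ge\varepsilon y\,(1-C\gamma-O(\varepsilon)).$$
By (2.1) and (5.1), $|\dot X|\le C_Dy_0^{1/2}\varepsilon$. So (5.2) gives $|\bar u_1|\le(C_Dy_0^{1/2}+O(\varepsilon))\,\varepsilon y$. For small $\gamma$ and $y_0$, we conclude that $\dot\xi\ge\varepsilon y/2>0$.

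The origin is itself a trajectory. Hence a particle carrying $\omega^1$ can cross into $\{\xi<0\}$ only at a height above $\varepsilon^2R$. It then stays in the cone and rises. Thus, within $\mathcal B$,
$$\{\omega^1>0,\ \xi<0\}\subset\{|\xi|\le y/10,\ y\ge\varepsilon^2R\}.\tag{6.1}$$

We can now bound $I(t,\ell)$ from below, for any $\ell$.

* The region $|z|\ge R$ contributes $O(\varepsilon)$, by Proposition 5.
* The region $\varepsilon^2R\le|z|\le R$ contributes $O(\varepsilon\ln\frac1\varepsilon)$.
* In $B_{\varepsilon^2R}$, the term $\omega^1$ contributes nonnegatively, by (6.1).
* In $B_{\varepsilon^2R}$, the constant $\omega^0$ contributes $O(\varepsilon)$, since the kernel is odd in $\xi$ and $m_X/m=1+O(|z|)$.

So $\Omega\ge\lambda_Q-O(\varepsilon\ln\frac1\varepsilon)$, which improves $(\star)$. Since $\omega$ is smooth, $\Omega$ is continuous in $t$ uniformly in $\ell$. Therefore $(\star)$ holds for all $t$ and all $\ell$.

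**Step 3: growth.**

Let $L$ now be a finite solution of (5.4), and let
$$\dot L_1=\Omega(t,L_1)+3C_2\varepsilon+4e^{-L_1/4}.$$
Choose $e^{-L_1(0)}<\min(c_2a,y_0/4)$ and $L(0)=L_1(0)+n_0$, where $n_0$ is a large absolute constant. Then $e^{-L_1}\le c_2R$ for all $t$. Choose $\varphi=1$ on the triangle $\mathcal T(0)$, where
$$\mathcal T(t)=\{y\ge0,\ \ \xi>e^{-L}+y/10,\ \ \xi+y<e^{-L_1}\}.$$

No particle enters $\mathcal T$ through its left side, by Lemma 4. On its right side, (5.3) with $\rho=e^{-L_1}$ gives
$$\tfrac d{dt}(\xi+y)\ge-\big(\Omega(t,L_1)+2C_2\varepsilon+2\rho^{1/4}\big)\rho>-\dot L_1\rho ,$$
so none enters there either. Hence $\omega^1=\gamma\varepsilon$ on $\mathcal T(t)$.

Let $n=L-L_1$. The difference $\Omega(t,L)-\Omega(t,L_1)$ involves only the annulus $e^{-L}/2\le|z|\le e^{-L_1}$. The triangle contains the sector
$$\{0<y<\xi,\ \ 2e^{-L}<|z|<e^{-L_1}/2\}.$$
Per unit of $\ln|z|$, the kernel of $I$ has integral $1/(2\pi)$ over this sector. Over the left half of the cone in (6.1), it has integral $-1/(101\pi)$. Therefore
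$$\dot n\ge\tfrac1{10}\gamma\varepsilon n-C\varepsilon-8e^{-L_1/4}.$$
The last term is negligible. Taking $n_0\ge10C/\gamma+2$, we get $n\ge e^{\gamma\varepsilon t/10}$.

Finally, $\omega=\varepsilon$ at the origin and $\omega=(1+\gamma)\varepsilon$ at $(e^{-L},0)$. So $\|\nabla\omega\|_{L^\infty}\gtrsim\varepsilon e^{L}\ge\varepsilon e^n$. ∎

## 7. Proof of Theorem 2

We may assume $\kappa\le1/5$. The constants $M,C_1,K_0,K_1,\delta$ are fixed below, in this order, and depend only on $\kappa$.

### 7.1. The data

Near $Q$ we have $Y(s_Q\pm\rho)=\mp k_\pm\rho^{-\nu}(1+O(\rho))$, with $k_\pm>0$. Choose $\alpha_0$ such that $\tanh(k_\pm e^{\nu\alpha_0})\ge1-\kappa$. Let $w\in C_c^\infty(\overline D)$ be any function with $|w|\le1$ such that
$$w=-\tanh Y\quad\text{on the part of the wall where }|Y|\le2\max(k_+,k_-)\,e^{\nu(\alpha_0+K_1)}.$$

We first show that the solution becomes prepared. For small $k>0$, consider the union of three open sets:

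* $\{|\psi_0|<k,\ y<y_0\}$;
* $\{|\psi_0|<k,\ |s-s_Q|<a/4,\ y<2b\}$;
* the set of points whose forward $U$-orbit lies in $\{y>b\}$.

This union is forward invariant under $U$. Indeed, the set $\{|\psi_0|<k,\ y_0\le y\le2b\}$ lies close to the two separatrices. Near the incoming one $y$ decreases, and near the outgoing one $y$ increases and $|s-s_Q|<a/4$.

Every $U$-orbit enters the union. By compactness, the union contains the image of $S$ at all large times $T_0$. Fix such a $T_0$, and then take $\eta\le\kappa$ and $\varepsilon$ small.

On $[0,T_0]$, Schauder estimates and a continuity argument give $\|\omega\|_{C^1}+\|\nabla_x\tilde\psi\|_{C^1}\lesssim\varepsilon$. So the flow is $C^1$-close to that of $U$, and $\omega(T_0)/\varepsilon$ is $C^1$-close to the transport of $w$ by $U$. Using also (G2) and its proof, we see that the solution is prepared at time $T_0$. We make $T_0$ the new time origin.

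Put $\alpha_1=\alpha_0+\lambda_QT_0$, which we may assume exceeds $\ell_a$, and put $L(0)=\alpha_1+K_1$. Define profiles $f_\pm$ on $\mathbb R$ by
$$f_\pm(\alpha)=\varepsilon\tanh\big(k_\pm e^{\nu(\min(\alpha,\alpha_1)-\lambda_QT_0)}\big)\quad\text{for }\alpha\ge\ell_a,$$
$$f_\pm(\ell_a-\ln\Lambda(t))=f_\pm(\ell_a)\,\theta(t)\quad\text{for }t\ge0 .$$
Let $f=f_++f_-$. Then
$$0\le(\ln f_\pm)'\le2\delta,\qquad 2(1-\kappa)\varepsilon\le f(\alpha_1)\le2\varepsilon .$$

Give each incoming particle a *label* $\alpha$. If it starts in $\mathcal B$, its label is its initial $\ell$. If it enters at time $t_0$, its label is $\ell_a-\ln\Lambda(t_0)$. With $\pm$ the sign of $\xi$, its vorticity satisfies
$$|\pm(\omega-c)-f_\pm(\alpha)|\le C\delta K_1f_\pm(\alpha)+O(\varepsilon h).\tag{7.1}$$

To see this, note first that the vorticity differs by $O(\varepsilon h)$ from the wall value below the particle at time $t_0$. This follows from (4.1) or from the initial $C^1$ bound.

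Next, outside $\{|\xi|<e^{-L(0)}\}$, the initial wall trace of $\omega/\varepsilon$ is as $C^1$-close as we wish to $-\tanh(e^{-\lambda_PT_0}Y)$. This gives (7.1) when $t_0=0$. For large $T_0$, the $Y$-derivative of the trace in $W$ is within a factor $1\pm\delta$ of $-e^{-\lambda_PT_0}$. So (4.2) gives (7.1) when $t_0>0$.

### 7.2. The bootstrap

Let $\ell_\alpha(t)$ solve $\dot\ell=\Omega(t,\ell)$ with $\ell_\alpha(0)=\alpha$. Let $A(t,\cdot)$ be the inverse of $\alpha\mapsto\ell_\alpha(t)$. Put
$$g_\pm(t,\ell)=f_\pm(A(t,\ell)),\qquad g=g_++g_- .$$
We assume $(\star)$ on $[0,T]$, together with the following three bounds for $e^{-L}\le\rho\le R$:
$$|v-I(-\xi,y)-(cy,0)|\le(C_1g+K\varepsilon E)\rho\qquad\text{if }|z|\le4M\rho,\tag{7.2}$$
$$|v_2/y-I|\le(C_1g+K\varepsilon E)(1+\ln^+(\rho/y))\qquad\text{if }|\xi|=\rho,\ y\le M\rho,\tag{7.3}$$
$$\partial_\ell\Omega\ge(1-\kappa)g/\pi-K\varepsilon E\qquad\text{if }\rho\ge8Me^{-L}.\tag{7.4}$$

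At $t=0$ we have $E\gtrsim1$ on this range, so the bounds hold strictly for large $K$. By (7.4), Proposition 5 and $|\partial_\ell\Omega|\le C\varepsilon$, we have $\Omega\ge\lambda_Q-O(K\varepsilon)$ for $\ell\le L$. This improves $(\star)$. We now improve (7.2)–(7.4).

**Step 1: the two scales separate.**

Let $n=L-\ell_{\alpha_1}$ and $\sigma=(1-\kappa)f(\alpha_1)/\pi$, so that $\sigma\ge\varepsilon/3$. Between $\ell_{\alpha_1}$ and $L$ we have $g=f(\alpha_1)$. While $n\ge\ln8M$, (5.4) and (7.4) give
$$\dot n\ge\sigma(n-C_3)-e,$$
where $C_3=C_M\ge\ln 8M$ and $e$ is negligible. Set
$$K_0=32C_1+10,\qquad K_1=K_0+C_3+1 .$$
Since $n(0)=K_1$, we obtain
$$L-\ell_{\alpha_1}\ge C_3+K_0e^{\sigma t}.\tag{7.5}$$

For $\alpha\le\alpha_1$, (7.4) and Proposition 5 give $\partial_\alpha\ell_\alpha=\exp\int\partial_\ell\Omega\,dt\ge\frac12$. Since $f_\pm$ is constant beyond $\alpha_1$,
$$0\le\partial_\ell\ln g_\pm\le4\delta .\tag{7.6}$$

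For $\rho\ge R$, Proposition 5 gives $A=\ell-\ln\Lambda+O(\varepsilon)$. Evaluating at $\rho=R$ and using monotonicity, we find $g\lesssim\varepsilon R^2$ for $\rho\ge R$. So (7.4) holds for all $\rho\ge8Me^{-L}$ if $E$ is replaced by $E+R$.

**Step 2: incoming particles remember their labels.**

We claim that along an incoming trajectory with label $\alpha$,
$$|\min(A(t,\ell),\alpha_1)-\min(\alpha,\alpha_1)|\le K_0.\tag{7.7}$$
Let $\mu=y/\rho\le M$. By (5.3), (7.2) and Proposition 5, there is a negligible $e$ with
$$|\dot\ell-\Omega|\le C_1g+e+2b^{1/2}\mu,\qquad\dot\mu\ge\lambda_Q\mu-C_1g-e.$$
Put $\beta_0=2b^{1/2}/\lambda_Q$, which is at most $1/M$. Then
$$|\dot\ell-\Omega|\le2C_1g+2e+\beta_0\dot\mu.$$

Let $\alpha'=\min(\alpha,\alpha_1)-K_0$ and $j=\ell-\ell_{\alpha'}$. At the entry time, $j\ge K_0/2-1=16C_1+4$.

Suppose that $16C_1\le j\le K_0$. By (7.5), the extended form of (7.4) applies on $[\ell_{\alpha'},\ell]$. By (7.6), $g$ varies there by at most a factor $2$. Hence, with another negligible $e'$,
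$$\frac{dj}{dt}\ge g\,(j/8-2C_1)-e'-\beta_0\dot\mu\ge-e'-\beta_0\dot\mu .$$
So $j$ decreases by at most $2$ during any time interval spent in this range. It follows that $j>0$ always, which means $A>\alpha'$.

If $\alpha+K_0\le\alpha_1$, the same argument with $j=\ell_{\alpha+K_0}-\ell$ gives $A<\alpha+K_0$. Otherwise the upper bound in (7.7) is automatic. This proves the claim.

**Step 3: the incoming vorticity.**

For incoming particles with $\rho\le R$, we claim that
$$|\pm(\omega-c)-g_\pm|\le C\delta K_1g+O(\varepsilon E).\tag{7.8}$$
By (7.7), we may replace $f_\pm(\alpha)$ by $g_\pm$ in (7.1). If the term $O(\varepsilon h)$ is at most $\delta f(\alpha)$, we are done.

Otherwise $f(\alpha)\lesssim\varepsilon h$, so $f(\alpha)(1+\ln(1/h))\lesssim\varepsilon$. By (7.3) and (7.7), Lemma 6 applies with $\beta=2C_1f(\alpha)$. It gives $h\lesssim(y/R)^{1/3}\lesssim E$, which proves (7.8).

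**Step 4: the outgoing vorticity.**

Let $O_r$ be the set of particles that are outgoing at time $t$ with $r/2\le\rho\le r$. Put $\ell_r=\ln(1/r)$. We claim that
$$\Big(\frac1{Mr^2}\int_{O_r}|\omega-c|^3\Big)^{1/3}\le Cg(t,\ell_r)+O\big(\varepsilon(r/R)^{1/6}\big),\tag{7.9}$$
where $C$ is absolute.

Suppose a particle became outgoing at time $t'$ and scale $\rho'=e^{-\ell'}$. Then
$$|\omega-c|\le Cg(t',\ell')+O\big(\varepsilon(\rho'/R(t'))^{1/6}\big).$$
There are three cases.

* If it was incoming with $|\xi|\le R$, this follows from (7.8).
* If it came from the core, then $g(t',\ell')=f(\alpha_1)\ge\varepsilon$.
* In all other cases, including $t'=0$, we have $\rho'\gtrsim R(t')$.

Afterwards $\rho/R$ increases and $\dot\ell\le-\Omega/2$. Since $g_t+\Omega g_\ell=0$, (7.6) gives $|\frac d{dt}\ln g|\le12\delta|\dot\ell|$ along the trajectory. So on $O_r$,
$$|\omega-c|\le Cg(t,\ell_r)(r/\rho')^{12\delta}+O\big(\varepsilon(r/R)^{1/6}\big).\tag{7.10}$$

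We now bound the area of the set of particles in $O_r$ with $\rho'\le re^{-k}$, where $k\ge1$. Each of them crossed the segment
$$\{y=Mre^{-k},\ |\xi|\le2re^{-k}\}$$
at some time $t''$. By (5.3), the flux through this segment is at most $CMr^2e^{-2k}(|\Omega(\cdot,\ell_r+k)|+\lambda_Q)$.

During $[t'',t]$ such a particle has $\ell\in[\ell_r,\ell_r+k]$. Therefore
$$|\Omega(\cdot,\ell_r+k)|+\lambda_Q\le Ck\,\Omega(\cdot,\ell)\le Ck|\dot\ell|.$$
The integral of the flux over $[t'',t]$ is thus at most $CMr^2k^2e^{-2k}$. Letting $t''$ approach the infimum of the crossing times, we obtain the same bound for the area. Summing (7.10) over $k$ proves (7.9), provided $36\delta<1$.

**Step 5: closing the bootstrap.**

In the core, $|\omega-c|\le4\varepsilon\le4g(t,L)$. In $\mathcal B$ we have $\varpi-\omega=O(\varepsilon|z|)$. Combining these facts with (7.6), (7.8) and (7.9) over dyadic annuli gives
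$$[\varpi-c]_\rho\le C_Mg+O(\varepsilon E)\qquad\text{for }e^{-L}\le\rho\le R.$$

On the half-disc $B$ of Lemma 2 we also have the pointwise bound $|\varpi-c|\le Cg+O(\varepsilon E)$. Indeed, if $4e^{-L}\le\rho\le R/2$, then $B$ consists of incoming particles and (7.8) applies. For smaller $\rho$ we have $g\ge\varepsilon$, and for larger $\rho$ we have $E\gtrsim1$.

Apply Lemma 1, and Lemma 2 with $\tau=\rho$ and $\varpi_0=c$. They give (7.2) and (7.3) with $C_Mg+O(\varepsilon E)$ in place of $C_1g+K\varepsilon E$. This constant $C_M$ does not depend on $C_1$. So we take $C_1=2C_M$ and $K$ large.

Finally, let $\rho\ge8Me^{-L}$. The derivative $\partial_\ell\Omega$ is an average, over radii $r\in[\rho/2,\rho]$, of
$$\frac2\pi\int_0^\pi\sin\phi\cos\phi\;(\varpi-c)(re^{i\phi})\,d\phi .$$
The part of this annulus inside $\mathcal F$ is outgoing, and $|\cos\phi|\le C/M$ there. By (7.9) it contributes at most $CM^{-2+4\delta}g+O(\varepsilon E)$ in absolute value. On the rest of the annulus, $\rho/(4M)\le|\xi|\le\rho$, and we use (7.6) and (7.8). The result is
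$$\partial_\ell\Omega\ge\frac g\pi\Big(1-CM^{-1}-C\delta(K_1+\ln M)\Big)-O(\varepsilon E).$$
Choose $M$ large, and later $\delta$ small, so that the bracket is at least $1-\kappa/2$. This improves (7.4).

All the bounds therefore hold for all time.

### 7.3. Conclusion

The two wall particles starting at $\xi=\pm e^{-L(0)}$ remain in $\mathcal F$, so their distance is at most $2e^{-L(t)}$. Their vorticities differ by at least $\varepsilon$. By (7.5),
$$\|\nabla\omega(t)\|_{L^\infty}\gtrsim\varepsilon\exp(e^{\sigma t}),\qquad\sigma\ge(1-\kappa)^2\frac{2\varepsilon}\pi\ge\frac{(1-\kappa)^2}{1+\kappa}\cdot\frac2\pi\|\omega_0\|_{L^\infty}.$$
Replacing $\kappa$ by $\kappa/3$ completes the proof. ∎
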